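# Classification of Riemann surfaces for Hermite–Padé asymptotics.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martínez-Finkelshtein, Rakhmanov and Suetin conjectured that Hermite–Padé asymptotics for $s$ functions with $p$ given branch points is always described by one of finitely many $(s+1)$-sheeted Riemann surfaces, singled out by a condition on the poles of an algebraic function. We prove that fewer than $2^{(p-1)(s+1)^2}$ surfaces satisfy this condition, and that they are exactly the surfaces which occur. For solutions of regular singular differential systems, the surface is selected by finitely many polynomial conditions with rational coefficients on the monodromy. For $s=1$ we obtain an exact count: the number of Stahl compact sets through $p$ points, taken with explicit multiplicities, is a Fibonacci number.

The main step encodes each surface, including its unknown branch points, by a linear representation of the fundamental group of the punctured plane over the field with two elements.

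Bibliography: 24 items.

## 1. Introduction.

### 1.1. Statement of the main theorems.

Fix a set $e=\{a_1,\dots,a_p\}\subset\mathbb C$ with $p\ge2$ and an integer $s\ge1$. Put $m=s+1$ and $S=\mathbb C\setminus e$. Let $\mathcal B_e$ be the class of germs holomorphic at infinity which continue meromorphically along every path in $S$. It contains the class $\mathcal A_e$ of [23]. In addition we admit poles, and branches other than the initial one may be singular at infinity.

A system $\vec f=(1,f_1,\dots,f_s)$ with $f_k\in\mathcal B_e$ is *independent* if its components are linearly independent over the field of single-valued meromorphic functions in $S$. For $s=1$ this says that $f_1$ is multivalued. Hermite–Padé polynomials of the first kind form any nonzero vector $q_n=(q_{n,0},\dots,q_{n,s})$ with $\deg q_{n,k}\le n$ and
$$R_n=q_n\cdot\vec f=q_{n,0}+q_{n,1}f_1+\dots+q_{n,s}f_s=O(z^{-ns-s}),\qquad z\to\infty. \tag{1}$$

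Nuttall [22] proposed to describe their behavior by means of an $m$-sheeted Riemann surface. In general this surface has branch points outside $e$, and neither their number nor their positions are known in advance. Our purpose is to find out which surfaces occur.

A *marked surface* is a connected compact Riemann surface $\mathcal R$ with a holomorphic map $\pi:\mathcal R\to\overline{\mathbb C}$ of degree $m$ and an unramified point $\infty^{(0)}\in\pi^{-1}(\infty)$. Its *$g$-function* is the harmonic function on $\mathcal R\setminus\pi^{-1}(\infty)$ such that
$$g=-s\log|z|+O(1)\ \text{ at }\infty^{(0)},\qquad g=\log|z|+O(1)\ \text{ at the other points over }\infty, \tag{2}$$
and the sum of $g$ over each fiber is zero. Let $u_0(z)\le\dots\le u_s(z)$ be the values of $g$ over $z$. The set $\Theta$ where two of them coincide is a finite union of analytic arcs.

The function $w=2\,\partial g/\partial z$, denoted $G'$ in [23], is meromorphic on $\mathcal R$. Its characteristic polynomial $P(z,w)$ over $\mathbb C(z)$ is a power of an irreducible polynomial. By (2) it has a simple root, so it is irreducible. Hence the functions $u_j$ determine the marked surface.

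**Definition 1.** $\widehat{\mathcal R}(e,s)$ is the set of isomorphism classes of marked surfaces for which all poles of $w$ lie over $e$.

**Theorem 1.** *The set $\widehat{\mathcal R}(e,s)$ is finite, and*
$$\frac{(m!)^{p-1}}{m}\ \le\ \#\widehat{\mathcal R}(e,s)\ \le\ |GL_m(\mathbb F_2)|^{p-1}<2^{(p-1)m^2}.$$
*Each of these surfaces is branched over at most $(p-1)s^2-2s+1$ points of $S$.*

Let $z:X\to S$ be the universal covering, $\Pi$ its deck group, and $\mathcal M$ the field of meromorphic functions on $X$. Fix a component $X_\infty$ of the preimage of a punctured neighborhood of infinity, and a generator $\gamma_\infty$ of its stabilizer. The group $\Pi$ is free of rank $p$, and $\gamma_\infty$ belongs to a free basis. We regard germs from $\mathcal B_e$ as elements of $\mathcal M$, placing the initial branch on $X_\infty$.

The next theorem connects Definition 1 with the polynomials (1).

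**Theorem 2.** *For each independent system $\vec f$ there is a unique surface $\mathcal R(\vec f)\in\widehat{\mathcal R}(e,s)$ with the following property. After multiplication of $q_n$ by suitable constants, the limit*
$$\phi(v)=\lim_{n\to\infty}\frac1n\log|q_n\cdot v|$$
*exists in $L^1_{\rm loc}(X)$ for every nonzero $v\in\mathcal M^m$. It is continuous and subharmonic, and the values of these limits at a point $x$ are exactly $u_0(z(x)),\dots,u_s(z(x))$.*

*Away from $\Theta$ the convergence also holds locally in capacity. For the remainder, $\phi(\vec f)=u_0$ on $X_\infty$ near infinity. The zero counting measures of $q_{n,k}$, divided by $n$, converge weakly to unit measures on $\Theta$. For given $e$ and $s$ only finitely many measures arise in this way.*

To state the converse, call $(\rho,v)$ a *monodromy datum* if $\rho:\Pi\to GL_m(\mathbb C)$ is a representation and $v$ is an eigenvector of $\rho(\gamma_\infty)$ whose orbit spans $\mathbb C^m$. By Plemelj's theorem [1, Ch. 3], every $\rho$ is the monodromy of a differential system with only regular singular points, all in $e\cup\{\infty\}$. Thus there is a holomorphic $Y:X\to GL_m(\mathbb C)$ of moderate growth with $Y(\gamma x)=Y(x)\rho(\gamma)^{-1}$.

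On $X_\infty$ the solution $h=Yv$ is a power of $z$ times a vector meromorphic at infinity. After renumbering its components, $\vec f=h/h_0$ is holomorphic at infinity. This system is independent, because a relation with single-valued coefficients would hold for all branches of $h$. We say that $\vec f$ *has the datum* $(\rho,v)$.

**Theorem 3.** *If $\vec f$ has the datum $(\rho,v)$, then $\mathcal R(\vec f)$ depends only on $(\rho,v)$. Every surface in $\widehat{\mathcal R}(e,s)$ is obtained from some datum. The set of data giving a fixed surface is constructible over $\mathbb Q$: it is a finite Boolean combination of sets defined by polynomial equations with rational coefficients in the entries of $v$ and of the monodromy matrices of the generators of $\Pi$.*

So $\widehat{\mathcal R}(e,s)$ is precisely the set of surfaces of Hermite–Padé asymptotics for independent systems in $\mathcal B_e$.

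For $s=1$ the sets $\Gamma=\pi(\{g=0\})$ are Stahl's compact sets of minimal capacity. Each is a finite forest whose ends belong to $e$. Let $d(z)$ be the number of arcs of $\Gamma$ issuing from $z\in\Gamma$, and let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers.

**Theorem 4.** *For every set $e$ of $p\ge2$ points,*
$$\sum_{\Gamma\supset e}\ \prod_{a\in e}F_{d(a)}\prod_{z\in\Gamma\setminus e}F_{d(z)-1}=F_{p-1},$$
*where the sum runs over the surfaces in $\widehat{\mathcal R}(e,1)$ whose compact set contains $e$. The largest possible number of such compact sets is $F_{p-1}$.*

### 1.2. Remarks. Earlier work.

**1.2.1. The conjecture.** Theorems 1 and 2 prove the conjecture of Martínez-Finkelshtein, Rakhmanov and Suetin for independent systems. It grew out of [21] and is stated in [23, §4.4]. Two details of its wording have to be corrected.

First, the number $\deg A-2$ of extra branch points proposed there is too small. The genus two surface of [3, Theorem 1] belongs to two functions with two branch points each, and it has four extra branch points.

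Second, the limit for the remainder may switch from one branch of $g$ to another. Take $f_1=((z-1)/(z+1))^\alpha$ with irrational $\alpha$. Two turns around $z=1$ form a closed path on $\mathcal R$, but they change the limit from $u_0$ to $u_1$.

**1.2.2. Previous results.** For $s=1$ the asymptotics is due to Stahl [24]. The related families of quadratic differentials are studied in [20]. The maximal numbers $1,1,2,3$ of compact sets for $p=2,3,4,5$ are listed in [23, §4.2.3], where $p\ge6$ is left open.

For $s\ge2$, asymptotics has been obtained for Markov systems on trees [11], for two pairs of branch points [2], [3], for functions meromorphic on a given $m$-sheeted surface [22], [18], and under the Angelesco condition [23].

A curve on which $w\,dz$ has imaginary periods is called a Boutroux curve. Bertola [4] proved local rigidity for a class of hyperelliptic ones. Eynard and Oukassi [8] address the existence and isolation of Boutroux curves with a given Newton polygon. We do not use these results.

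**1.2.3. Systems in general position.** Consider $f_k=\prod_{a\in e_k}(z-a)^{\alpha_{a,k}}$ with $\sum_a\alpha_{a,k}=0$ and fixed sets $e_k$. By Theorem 3, the surface depends only on the sets $e_k$, unless the numbers $\exp(2\pi i\alpha_{a,k})$ lie in a proper algebraic subset. This agrees with the expectation in [23, §1.2.3].

**1.2.4. What is not proved.** The systems constructed in Theorem 3 may branch at infinity on other sheets, and we do not claim that they can be chosen in $\mathcal A_e$. An exact count is obtained only for $s=1$.

### 1.3. Methods.

A surface with no extra branch points is described by a representation of $\Pi$ in a symmetric group. We show that a general surface from $\widehat{\mathcal R}(e,s)$ is described by a linear representation. The link is an equivariant family of non-Archimedean norms whose values are the branches of $g$. Such a family exists over $\mathbb F_2$ and over $\mathbb C$, and it is determined by the representation and one line. The field $\mathbb F_2$ gives finiteness, and the field $\mathbb C$ gives the systems of Theorem 3.

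These families are close to harmonic maps into buildings and their spectral curves [12], [16], but we use only plane potential theory to study them. In dimension two, Lemma 1 is essentially the lemma on lower envelopes of Eremenko and Sodin [6]. The construction in §3 is modeled on non-abelianization by spectral networks [9], [5], [19] and on sheaf quantization of exact Lagrangians [13]. We need it for arbitrarily degenerate curves, and give a direct proof.

## 2. Fields of norms.

### 2.1. Linear algebra.

Let $V$ be an $m$-dimensional space over a field $k$. A (logarithmic) *seminorm* is a function $\alpha:V\to[-\infty,\infty)$ such that
$$\alpha(0)=-\infty,\qquad \alpha(cv)=\alpha(v)\ \ (c\in k^*),\qquad \alpha(v+v')\le\max(\alpha(v),\alpha(v')).$$
It is a *norm* if it is finite on $V\setminus\{0\}$. The subspaces $\{\alpha\le t\}$ form its *flag*.

A basis is *adapted* if it contains a basis of each subspace of the flag. Equivalently, $\alpha(\sum c_jv_j)=\max\{\alpha(v_j):c_j\ne0\}$. Every nonzero vector belongs to an adapted basis, and any two flags have a common adapted basis. The numbers $\alpha(v_j)$, in increasing order, are the *values* $u_0\le\dots\le u_s$ of $\alpha$. Put
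$$\det\alpha=\sum_ju_j=\min_B\sum_{v\in B}\alpha(v), \tag{3}$$
where $B$ runs over all bases. For a norm, the minimizing bases are exactly the adapted ones.

Let linear forms $\ell_i$ span $V^*$, and let the real numbers $c_i$ be bounded above. For the norm $\alpha(v)=\sup\{c_i:\ell_i(v)\neq0\}$ we have
$$\det\alpha=\sup\Big\{\sum_{i\in I}c_i:\ (\ell_i)_{i\in I}\text{ is a basis of }V^*\Big\}. \tag{4}$$
Indeed, every basis defines a norm not exceeding $\alpha$. For a finite family, the basis chosen greedily by decreasing $c_i$ defines $\alpha$ itself. In general, finite subfamilies approximate $\alpha$ uniformly, since each subspace $\{\alpha\le t\}$ is cut out by finitely many forms with $c_i>t$.

For two norms $\alpha,\beta$, let $d_r(\alpha,\beta)$ be the sum of the $r$ largest differences $\alpha(v_j)-\beta(v_j)$ in a common adapted basis. Then
$$d_r(\alpha,\beta)=\inf_{t\in\mathbb R}\big[\det\max(\alpha,\beta+t)-\det\beta-(m-r)t\big], \tag{5}$$
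$$d_r(\alpha,\beta)=\max_{\dim W=r}\big(\det\alpha|_W-\det\beta|_W\big). \tag{6}$$
Formula (5) is immediate in the common basis. For (6), apply (4) to the coordinate forms restricted to $W$; equality holds on a coordinate subspace. By (6), $d_r$ satisfies the triangle inequality.

### 2.2. Subharmonic fields.

A *subharmonic field* on a domain is a family of seminorms $\phi_z$ on $V$ such that each function $\phi(v):z\mapsto\phi_z(v)$ is subharmonic or identically $-\infty$. It is locally bounded above uniformly in $v$.

Continuity and Lipschitz continuity of a field of norms are always meant uniformly in $v\ne0$. A continuous field has only countably many different flags. Indeed, nearby flags refine the flag at a given point, so the flag is locally constant on each set where its length is fixed.

**Lemma 1.** *If $\phi$ is a subharmonic field, then $\det\phi$ is subharmonic or identically $-\infty$.*

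*Proof.* By (3), $\det$ commutes with decreasing limits. Truncating from below and shrinking the domain, we may assume $|\phi|\le M$ on nonzero vectors. Put
$$\phi^\varepsilon_z(v)=\sup_\zeta\big(\phi_\zeta(v)-|z-\zeta|^2/\varepsilon\big).$$
On a relatively compact subdomain, for small $\varepsilon$, this is a Lipschitz field. It is subharmonic, being a continuous supremum of translates. It decreases to $\phi$ as $\varepsilon\downarrow0$, so it suffices to treat $\phi^\varepsilon$.

The norm $\phi_z^\varepsilon+|z|^2/\varepsilon$ is a supremum of fixed norms shifted by affine functions of $z$. By (4), the function $\det\phi^\varepsilon+m|z|^2/\varepsilon$ is convex. The functions $\phi^\varepsilon(v)+|z|^2/\varepsilon$ are also convex. Hence the singular part of $\Delta\det\phi^\varepsilon$ is nonnegative. By Alexandrov's theorem [7, §6.4], all these functions have second order Taylor expansions almost everywhere, and the expansions give the absolutely continuous parts of their Laplacians.

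Countably many sets $E_B=\{z:B\text{ is adapted to }\phi^\varepsilon_z\}$ cover the domain. On $E_B$ we have $\det\phi^\varepsilon=\sum_{v\in B}\phi^\varepsilon(v)$, so the Taylor polynomials of the two sides agree at almost every density point. Therefore the absolutely continuous part of $\Delta\det\phi^\varepsilon$ is also nonnegative. ∎

Call a subharmonic field of norms *harmonic* if $\det\phi$ is harmonic and only countably many flags occur.

**Lemma 2.** *If $\psi$ is a subharmonic field of norms and $\phi$ is harmonic, then $d_r(\psi_z,\phi_z)$ is subharmonic.*

*Proof.* Put $t=\operatorname{Re}\tau$ in the bracket in (5). The resulting function of $(z,\tau)$ is upper semicontinuous by (3), and subharmonic on complex lines by Lemma 1. So it is plurisubharmonic, and it does not depend on $\operatorname{Im}\tau$. Kiselman's minimum principle [17] states that the infimum of such a function over $\tau$ is subharmonic. ∎

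Comparing with the norm equal to zero on $V\setminus\{0\}$, we see that the sums $U_j=u_j+\dots+u_s$ are subharmonic for every subharmonic field of norms.

### 2.3. Regularity of harmonic fields.

A basis *splits* $\phi$ on an open set if it is adapted at every point and the functions $\phi(v_j)$ are harmonic there.

**Lemma 3.** *Let $\phi$ be a harmonic field with values $u_j$, and put $\lambda_j=2\,\partial u_j/\partial z$. Then:*

*(a) $\phi$ is locally Lipschitz;*

*(b) $\prod_j(w-\lambda_j(z))$ coincides almost everywhere with a polynomial $P(z,w)$ in $w$ whose coefficients are holomorphic in $z$;*

*(c) $\phi$ splits near every point $z_0$ at which $P(z_0,\cdot)$ has simple roots.*

*Proof.* (a) Since $u_s$ is locally bounded above and $U_0$ is harmonic, all $u_j$ are locally bounded. Locally bounded subharmonic functions belong to $W^{1,2}_{\rm loc}$. Hence so do $U_j$, $u_j$ and $\phi(v)$. At each point $\phi(v)$ equals one of the $u_j$, so $|\nabla\phi(v)|\le\sum_j|\lambda_j|$ almost everywhere.

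The maximum defining $d_1(\phi_{z+\xi},\phi_z)$ is attained on a fixed countable set of vectors. Thus for each small $\xi$ and almost every $z$,
$$d_1(\phi_{z+\xi},\phi_z)\le|\xi|\int_0^1\sum_j|\lambda_j(z+t\xi)|\,dt .$$
The left side is subharmonic in $z$ by Lemma 2. The mean value inequality bounds it locally by $C|\xi|$.

(b) Countably many closed sets $E_B=\{z:B\text{ is adapted to }\phi_z\}$ cover the domain. Almost everywhere on $E_B$, the numbers $2\,\partial\phi(v)/\partial z$, $v\in B$, are the $\lambda_j$.

Fix $\xi_1,\dots,\xi_N\in\mathbb C$ and a compact set. Rademacher's theorem and the continuity of translations in $L^1$ give the following. Outside a subset whose measure tends to zero with $\varepsilon$, the norms $\phi_z$ and $\phi_{z+\varepsilon\xi_i}$ have a common adapted basis, and
$$\phi_{z+\varepsilon\xi_i}(v_j)-\phi_z(v_j)=\varepsilon\operatorname{Re}(\xi_i\lambda_j(z))+o(\varepsilon). \tag{7}$$

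Let $H(\lambda)=\max_i(\operatorname{Re}(\xi_i\lambda)+t_i)$. The functions
$$\varepsilon^{-1}\big[\det\max_i(\phi_{z+\varepsilon\xi_i}+\varepsilon t_i)-\det\phi_z\big]$$
are subharmonic by Lemma 1 and locally uniformly bounded by (a). By (7) they tend in measure to $\sum_jH(\lambda_j)$. So this sum agrees almost everywhere with a locally bounded subharmonic function. By approximation the same is true for every convex $H$. On a disc, the real and imaginary parts of $\lambda^r$ are differences of convex functions. Hence $\sigma_r=\sum_j\lambda_j^r\in W^{1,2}_{\rm loc}$.

It remains to show that $\bar\partial\sigma_r=0$ almost everywhere. We use induction on $m$. Almost everywhere on $\{u_0=u_s\}$, the function $\sigma_r$ equals the holomorphic function $m\,(2m^{-1}\partial\det\phi/\partial z)^r$. So $\bar\partial\sigma_r=0$ almost everywhere on that set.

At any other point, choose $t$ strictly between two consecutive distinct values. By (a), the subspace $W=\{\phi_z\le t\}$ is constant nearby. The formula $\phi(v+W)=\phi(v)$, $v\notin W$, defines a subharmonic field on $V/W$. The determinants of the fields on $W$ and $V/W$ are subharmonic and add up to $\det\phi$. So both fields are harmonic, and the induction hypothesis applies to them.

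(c) Let $w_j$ be the holomorphic roots of $P$ near $z_0$, and let $g_j=\operatorname{Re}\int w_j\,dz$. Choose a disc $D\ni z_0$, an open convex cone $C$ and the numbering so that $\operatorname{Re}(\xi w_j(z))$ strictly increases with $j$ for $z\in D$, $\xi\in C$. We claim that
$$d_r(\phi_z,\phi_{z'})=\sum_{j\ge m-r}\big(g_j(z)-g_j(z')\big),\qquad z,z'\in D,\quad z-z'\in C. \tag{8}$$

Divide $[z',z]$ into equal parts and apply the triangle inequality. With $z-z'$ fixed, (7) shows that the resulting upper bound tends to the right side of (8) in $L^1_{\rm loc}$ as a function of $z'$. By continuity, the inequality $\le$ holds everywhere.

By Lemma 2, the difference of the two sides of (8) is plurisubharmonic on the convex set of pairs in question. By Baire's theorem some $E_B$ contains a subdisc of $D$. There the functions $\phi(v)$, $v\in B$, are subharmonic with a harmonic sum. They are therefore harmonic and equal the $g_j$ up to constants. Equality holds in (8) for pairs in this subdisc, and the maximum principle proves (8).

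Take $z_\pm=z_0\pm\xi$ with small $\xi\in C$. By (8), we can choose a common adapted basis for $\phi_{z_+},\phi_{z_-}$ and the constants in $g_j$ so that $\phi_{z_\pm}(v_j)=g_j(z_\pm)$. Then $\det\phi=\sum g_j$.

Let $W^+=\operatorname{span}(v_j,\dots,v_s)$ and $W^-=\operatorname{span}(v_0,\dots,v_j)$. For $z$ near $z_0$, compare $\phi_z$ with $\phi_{z_-}$ on $W^+$ and with $\phi_{z_+}$ on $W^-$. By (6) and (8),
$$\det\phi_z|_{W^+}\le\sum_{i\ge j}g_i(z),\qquad \det\phi_z|_{W^-}\le\sum_{i\le j}g_i(z).$$
Choose bases of $W^\pm$ which are adapted to $\phi_z$ and contain $v_j$. Their union is a basis of $V$, so (3) gives
$$\det\phi_z+\phi_z(v_j)\le\sum_ig_i(z)+g_j(z).$$
Thus $\phi_z(v_j)\le g_j(z)$ for all $j$. By (3) again, these are equalities and the basis is adapted. ∎

We shall need to compare splitting bases. Suppose $\phi(v_j)=\phi(v_j')=g_j$ for two such bases near a point as in (c), and write $v'_j=\sum_i c_{ij}v_i$. If $c_{ij}\ne0$, then $g_i\le g_j$ on an open set. The maximum principle gives
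$$c_{ij}\ne0,\ i\ne j\quad\Longrightarrow\quad g_i<g_j . \tag{9}$$
So the transition matrix is triangular, with nonzero diagonal.

## 3. Proof of theorem 1.

### 3.1. Realizations. Uniqueness.

Let $\Pi$ act on $V$ by semilinear maps. A field on $X$ is *equivariant* if $\phi_{\gamma x}(\gamma v)=\phi_x(v)$.

**Definition 2.** A *realization* of $\mathcal R\in\widehat{\mathcal R}(e,s)$ is a continuous equivariant subharmonic field on $X$ whose values at $x$ are the values of $g$ over $z(x)$.

A realization is harmonic, with $\det\phi=0$. By Lemma 3 it splits locally outside the preimage of a finite set, and the functions $\phi(v_j)$ are the branches of $g$.

Near infinity $u_0<u_1$. Hence on $X_\infty$, for large $|z|$, the vectors of least norm form a fixed line. We call it the *principal line*. It is invariant under $\gamma_\infty$.

**Lemma 4.** *The orbit of the principal line spans $V$. Two realizations on $V$, of possibly different surfaces, coincide if they have the same action of $\Pi$ and the same principal line.*

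*Proof.* Let $W$ be the span of the orbit. The function $\det\phi|_W$ descends to a subharmonic function on $S$. It is bounded near $e$, so it extends to $\mathbb C$. At infinity it equals $(\dim W-m)\log|z|+O(1)$. The maximum principle forces $W=V$.

Let $\psi,\phi$ be two realizations as in the statement. The function $d_1(\psi,\phi)$ descends to $S$ and is subharmonic. It is bounded near $e$, and also near infinity because the principal lines agree. So it is a constant $c$.

Let $v_j$ split $\phi$ on a disc. Each function $\psi(v_j)-\phi(v_j)-c$ is subharmonic and nonpositive. It is therefore identically zero or everywhere negative. In the first case call the corresponding sheet of the surface of $\phi$ *tight*.

By (9), tightness does not depend on the splitting basis. By equivariance, it does not depend on the lift of the disc to $X$. So it is a locally constant property on the surface minus a finite set, which is connected. Some sheet is tight, since $c=\max_j(\psi(v_j)-\phi(v_j))$. Hence all sheets are tight.

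At points where the numbers $\phi(v_j)$ are distinct, this gives $\psi=\phi+c$. By continuity the equality holds everywhere. Both determinants vanish, so $c=0$. ∎

### 3.2. Gluing of local models.

From here to the end of §3, $k$ is $\mathbb F_2$ or $\mathbb C$, and actions are linear.

We work in a slightly more general setting. Let $\Omega$ be a plane domain and $\pi:\Sigma\to\Omega$ a proper holomorphic map of any degree $m$. Let $g$ be harmonic on $\Sigma$. Assume that $w=2\,\partial g/\partial z$ is holomorphic on $\Sigma$ and takes $m$ distinct values over each point outside a finite set $Z$.

A *model* on an open subset of $\Omega$ is a continuous subharmonic field on $k^m$ whose values are those of $g$. A model splits locally outside $Z$. Each $\phi(v)$ is a continuous selection of the values of $g$, so its local Lipschitz constant is at most $\sup|w|$.

For an endomorphism $N$ put
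$$\|N\|_z=\max_{v\ne0}\big(\phi_z(Nv)-\phi_z(v)\big).$$
This is a locally Lipschitz field of norms on matrices, and $\|NN'\|\le\|N\|+\|N'\|$. If $\|N\|<0$, then $1+N$ is an isometry. In a splitting basis,
$$\|N\|=\max\{g_i-g_j:N_{ij}\ne0\}. \tag{10}$$

An *atlas* consists of models on open sets $O_\alpha$ and locally constant matrices $t_{\alpha\beta}$ on $O_\alpha\cap O_\beta$, which are isometries from the model $\beta$ to the model $\alpha$. Its *defects* are defined by
$$t_{\alpha\beta}t_{\beta\gamma}=(1+c_{\alpha\beta\gamma})\,t_{\alpha\gamma}.$$
The atlas has *precision* $\tau$ if $\|c_{\alpha\beta\gamma}\|<-\tau$ at every point. It is *exact* if all defects vanish. An exact atlas is a local system with a field of norms. On the universal covering it gives a representation and an equivariant field.

**Lemma 5.** *Suppose there is a model near each point of $Z$. Then every compact $K\subset\Omega$ has a neighborhood with an exact atlas.*

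*Proof.* **Step 1: positive precision.** Take small disjoint discs $D_b$ with models, centered at the points $b\in Z$. By (9), the diagonal parts of the transitions between splitting bases define a local system of rank one on $\pi^{-1}(D_b\setminus\{b\})$.

These systems extend to a rank one local system $L$ on $\pi^{-1}(\Omega\setminus Z)$. Indeed, $\Sigma$ has no compact components, so the loops around the points of $\pi^{-1}(Z)$ are independent in the homology of the punctured surface. Any prescribed holonomies then extend to a character, because $k^*$ is divisible or trivial.

Take smaller discs $D_b'\Subset D_b$ around the points $b$. Cover the rest of $\Omega$ by discs which avoid $Z$. Choose them so small that any one meeting $D_b'$ lies in $D_b$ and carries a splitting basis of that model. On each of these discs take the diagonal model on $\pi_*L$, in which the summand of the $j$-th sheet has norm $g_j$.

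Between two diagonal models use the transition of $\pi_*L$. Between a diagonal model and the model on $D_b'$ use a splitting basis which induces the chosen identification with $L$. In a splitting basis every defect has zero diagonal. By (9) and (10) its norm is negative. Passing to a finite cover of $K$ and shrinking it, we obtain an atlas of some precision $\tau>0$ near $K$.

**Step 2: the obstruction to doubling the precision.** Let an atlas of precision $\tau$ be given on an open set $O\supset K$. In each chart let $\mathcal I_\tau$ be the sheaf of locally constant matrices $N$ with $\|N\|<-\tau$.

Since $\mathcal I_\tau\mathcal I_\tau\subset\mathcal I_{2\tau}$, conjugation by $1+\mathcal I_\tau$ acts trivially on $\mathcal I_\tau/\mathcal I_{2\tau}$. So conjugation by the $t_{\alpha\beta}$ glues these quotients into one sheaf $\mathcal F$ of vector spaces on $O$. By associativity, the defects form a Čech 2-cocycle with values in $\mathcal F$.

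Suppose that $H^2(K,\mathcal F)=0$. Shrink $O$ and refine the cover. The cocycle then becomes the coboundary of a cochain represented by sections $N_{\alpha\beta}$ of $\mathcal I_\tau$; here we use the standard properties of Čech cohomology on paracompact spaces [10, II.4.11, II.5.10]. The isometries $(1-N_{\alpha\beta})t_{\alpha\beta}$ form an atlas of precision $2\tau$.

On a fixed neighborhood of $K$, every nonzero matrix satisfies $\|N\|\ge u_0-u_s\ge-C$. So finitely many doublings give an exact atlas.

**Step 3: $H^2(K,\mathcal F)=0$.** Let $N$ be a section of $\mathcal I_\tau$ on a disc $D$ inside a chart. It defines a morphism $k_D\to\mathcal F$, where $k_D$ is the constant sheaf extended by zero. Hence it gives a map
$$k=H^2_c(D,k)\to H_c^2(O,\mathcal F)\to H^2(K,\mathcal F).$$
For $z\in D$, denote the image of $1$ by $[N]_z$. It does not change when $D$ is shrunk, so it depends only on the germ of $N$ at $z$. It is linear in $N$ and locally constant in $z$, and it vanishes for $z\notin K$.

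These classes span $H^2(K,\mathcal F)$. Indeed, the direct sum of all the sheaves $k_D$ maps onto $\mathcal F$. Compactly supported cohomology commutes with direct sums, and on open subsets of the plane it vanishes above degree two [15, Ch. III]. So both maps
$$\bigoplus H^2_c(D,k)\to H_c^2(O,\mathcal F)\to H^2(K,\mathcal F)$$
are onto.

Define on $O$
$$\theta(z)=\max\Big(\{\tau\}\cup\{-\|N\|_z:\ \|N\|_z<-\tau,\ [N]_z\ne0\}\Big).$$
This does not depend on the chart. It suffices to prove that $\theta\equiv\tau$.

The function $\theta$ is continuous. To see this, let $C$ be a local Lipschitz constant of $\|\cdot\|$. If $\theta(z)>\tau+C|z-z'|$, a matrix which is extremal at $z$ stays in $\mathcal I_\tau$ along $[z,z']$ and keeps its nonzero class. So $\theta(z')\ge\theta(z)-C|z-z'|$. In the remaining case this inequality is trivial.

Let $z\notin Z$ and $\theta(z)>\tau$. Expand an extremal matrix in the matrix units $E_{ij}$ of a splitting basis. By (10), each unit which occurs has norm at most $-\theta(z)$ at $z$. By linearity one of them has a nonzero class. For this unit,
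$$\theta\ge-\|E_{ij}\|=g_j-g_i\quad\text{near }z,\text{ with equality at }z.$$
So $\theta$ satisfies the mean value inequality at $z$. It also does so wherever $\theta=\tau$.

Thus $\theta$ is subharmonic off the finite set $Z$, and by continuity in all of $O$. It equals $\tau$ outside $K$. The maximum principle gives $\theta\equiv\tau$. ∎

### 3.3. Existence of realizations.

We pass to limits by means of a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. The ultrapower $k^{\mathcal U}$ is isomorphic to $k$. This is clear for $\mathbb F_2$. For $\mathbb C$, the ultrapower is an algebraically closed field of characteristic zero with the cardinality of the continuum.

Let $\phi^\nu$ be subharmonic fields on $k^m$, defined on domains which exhaust a given domain. Assume that they are locally Lipschitz uniformly in $\nu$ and that their values converge. Put
$$\phi_z\big((v_\nu)\big)=\lim_{\mathcal U}\phi^\nu_z(v_\nu). \tag{11}$$
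This is a field of norms on $(k^{\mathcal U})^m\cong k^m$. The limit is locally uniform in $z$, so the field is subharmonic and locally Lipschitz. A sequence of adapted bases gives an adapted basis, so its values are the limiting ones. If each $\phi^\nu$ is equivariant for a representation $\rho_\nu$ of $\Pi$, then $\phi$ is equivariant for the representation $(\rho_\nu)$.

**Lemma 6.** *Every $\mathcal R\in\widehat{\mathcal R}(e,s)$ has a realization over $\mathbb F_2$ and a realization over $\mathbb C$.*

*Proof.* By Definition 1, the setting of §3.2 applies with $\Omega=S$. We first construct a model near $b\in Z$. By taking direct sums, it suffices to treat one point over $b$, with local parameter $\zeta$ and $z-b=\zeta^r$. Write $g=\operatorname{Re}G$ there. The case $r=1$ is trivial.

Let $r=2$. The odd part $G_-$ of $G$ is nonzero, because $w$ separates the sheets. It vanishes to an odd order $l\ge3$, because $w$ has no pole. The values of $g$ are $g_+\pm|\operatorname{Re}G_-|$ with $g_+$ harmonic in $z$, and they coincide on $l$ arcs issuing from $b$.

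Assign lines in $k^2$ to the $l$ sectors so that adjacent sectors receive different lines. Three lines suffice, and even $\mathbb F_2^2$ has three. In each sector give the smaller value to the vectors of its line, and the larger value to all other vectors. Near an arc, the two adjacent lines give a splitting basis. So this continuous field is subharmonic outside $b$, and hence also at $b$.

Let $r\ge3$. Keep the function $w(\zeta)$ and perturb the covering:
$$z-b=\zeta^r+\varepsilon\zeta,\qquad G_\varepsilon(\zeta)=G(0)+\int_0^\zeta w(t)\,(rt^{r-1}+\varepsilon)\,dt .$$
For small $\varepsilon\ne0$ these data satisfy the assumptions of §3.2 over a fixed disc, and all ramification points have index two. By the previous case and Lemma 5, they have a model on a fixed smaller disc. The Lipschitz constants are bounded by $\sup|w|$. Letting $\varepsilon\to0$ in (11), we obtain the required model.

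Finally, exhaust $S$ by large closed discs with small open discs around the points of $e$ removed. Their interiors have fundamental group $\Pi$. Lemma 5 gives equivariant fields on the preimages of these interiors, which exhaust $X$. A last application of (11) gives a realization. ∎

### 3.4. Counting.

Put $\mathcal G=GL_m(\mathbb F_2)$. By Lemmas 6 and 4, each surface gives a representation $\rho:\Pi\to\mathcal G$ and a vector $v$, fixed by $\rho(\gamma_\infty)$, whose orbit spans $\mathbb F_2^m$. By Lemma 4, different surfaces give nonconjugate pairs $(\rho,v)$.

There are $|\mathcal G|$ pairs $(T,v)$ with $T\in\mathcal G$, $v\ne0$ and $Tv=v$. So there are at most $|\mathcal G|^p$ pairs $(\rho,v)$. The group $\mathcal G$ acts freely on them, because the orbit of $v$ spans. This proves the upper bound.

Every marked surface unbranched over $S$ belongs to $\widehat{\mathcal R}(e,s)$. Send $\gamma_\infty$ to any permutation of $\{0,\dots,s\}$ fixing $0$. Send a second free generator to the cycle $(0\,1\dots s)$, and the remaining $p-2$ generators to arbitrary permutations. By Riemann's existence theorem this gives $s!\,(m!)^{p-2}$ different marked surfaces, which is the lower bound.

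Near $a\in e$ all branches of $w$ are $O(|z-a|^{-1+1/m})$. So the discriminant of $P$ has a pole of order at most $s^2$ at $a$. At infinity,
$$w_0-w_j=O(|z|^{-1}),\qquad w_i-w_j=O(|z|^{-1-1/s})\qquad(i,j\ge1).$$
So the discriminant vanishes there to order at least $2s+s^2-1$. It therefore has at most $(p-1)s^2-2s+1$ zeros in $S$. Theorem 1 is proved. ∎

## 4. Proofs of theorems 2 and 3.

### 4.1. The surface associated with a field.

**Lemma 7.** *Let $\Pi$ act semilinearly on $V$, and let the orbit of $f\in V$ span $V$. Let $\phi\not\equiv-\infty$ be an equivariant subharmonic field with countably many flags. Suppose that*
$$\phi(v)\le\log^+|z|+C\ \text{ on }X\text{ for all }v,\qquad \phi(f)\le-s\log|z|+C\ \text{ on }X_\infty\text{ near }\infty. \tag{12}$$
*Then, after subtracting a constant, $\phi$ realizes a surface from $\widehat{\mathcal R}(e,s)$, and $f$ spans the principal line.*

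*Proof.* The subspace $W=\{v:\phi(v)\equiv-\infty\}$ is proper and invariant, so $f\notin W$. Consider the induced field on $V/W$. Its determinant is not identically $-\infty$. Otherwise, since there are countably many flags, some $\phi(v)$ with $v\notin W$ would equal $-\infty$ on a set of positive measure.

By Lemma 1 and (12), this determinant descends to a subharmonic function on $\mathbb C$. Near infinity it is at most $-\dim W\cdot\log|z|+C'$. Hence $W=0$ and $\det\phi$ is constant. Normalize the constant to zero. Then $\phi$ is harmonic and the $u_j$ are bounded near $e$. Near infinity (12) gives
$$u_0=\phi(f)=-s\log|z|+O(1),\qquad u_j=\log|z|+O(1)\quad(j\ge1), \tag{13}$$
where $\phi(f)$ is taken on $X_\infty$.

The polynomial $P$ of Lemma 3 has coefficients holomorphic in $S$. The sums $U_j$ extend across $a\in e$ as bounded subharmonic functions. So the roots $\lambda_j$ are square integrable near $a$. The function $\sum|\lambda_j|^2$ is subharmonic, and the mean value inequality gives
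$$\lambda_j=o(|z-a|^{-1}).$$

Near infinity $u_0=\phi(f)=-U_1$ is both subharmonic and superharmonic. So $\lambda_0=-s/z+O(z^{-2})$ is holomorphic there. For $j\ge1$ the functions $U_j-(m-j)\log|z|$ are bounded and subharmonic. The preceding argument gives $\lambda_j=1/z+o(1/z)$. Thus the coefficients of $P$ are rational.

Consider a monic factor of $P$ over $\mathbb C(z)$. The sum of its roots is rational, has no finite poles, and vanishes at infinity. So it is zero. No proper nonempty part of the list $-s,1,\dots,1$ has sum zero. Hence $P$ is irreducible. Let $\mathcal R$ be its Riemann surface, marked by the branch $\lambda_0$.

Off the finitely many zeros of the discriminant, Lemma 3(c) provides harmonic germs $g_j$ whose derivatives $2\,\partial g_j/\partial z$ are the roots of $P$. The set of these germs is determined by the functions $u_j$. They therefore define a single-valued harmonic function on $\mathcal R$ minus a finite set. It is bounded near the punctures over $\mathbb C$, and so extends across them. By (13) it is the $g$-function of $\mathcal R$. The roots of $P$ are finite outside $e$, so $\mathcal R\in\widehat{\mathcal R}(e,s)$. ∎

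### 4.2. Proof of theorem 2.

Let $\Pi$ act on $\mathcal M^m$ by $(\gamma v)(x)=v(\gamma^{-1}x)$. The span of the orbit of $\vec f$ is invariant. Its reduced echelon basis is unique, hence invariant, and so has single-valued entries. If the span were proper, a nonzero linear form with single-valued coefficients would annihilate $\vec f$. So independence implies that the orbit spans $\mathcal M^m$.

Let $k\subset\mathcal M$ be a countable invariant subfield containing the $f_j$, and put $V=k^m$. The orbit of $\vec f$ spans $V$. Normalize the polynomials by $\max_j\max_{|z|\le1}|q_{n,j}|=1$. The maximum principle and (1) give, for a fixed large $r$,
$$|q_{n,j}(z)|\le\max(1,|z|)^n,\qquad |R_n(z)|\le Cr^n(r/|z|)^{ns}\quad(|z|\ge r). \tag{14}$$

A sequence of subharmonic functions on a domain, locally bounded above, has a subsequence which converges in $L^1_{\rm loc}$ or tends locally uniformly to $-\infty$ [14, Theorem 3.2.12]. Clearing the denominators of $v$ changes $n^{-1}\log|q_n\cdot v|$ by a term tending to zero in $L^1_{\rm loc}$. Hence every subsequence has a further subsequence along which the limits $\phi(v)$ exist for all $v\in V$.

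The seminorm relations and equivariance hold almost everywhere. They then hold everywhere, since the functions are subharmonic. The normalization excludes $\phi\equiv-\infty$, and (14) gives (12). By Lemma 7, $\phi=\phi^0+c$, where $\phi^0$ is a realization with principal line $k\vec f$.

By Lemma 4, $\phi^0$ does not depend on the subsequence. The functions $n^{-1}\log\max_j|q_{n,j}|$ tend to $u_s+c$, where $u_s$ is the largest value of $\phi^0$. Hartogs' lemma and the normalization give $c=-\max_{|z|\le1}u_s$. So the whole sequence converges. Multiplying $q_n$ by $\exp(-nc)$, we get $\phi=\phi^0$.

Every $v\in\mathcal M^m$ belongs to $k^m$ for some countable invariant $k$. Enlarging $k$ extends the limit field. This does not change the values, because on a dense set there are already $m$ distinct ones. So the surface is the same for all $k$. It is unique, because the values determine it.

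On a disc over $S\setminus\Theta$, the function $\phi(v)$ equals one of the $u_j$ and is harmonic. So $q_n\cdot v$ has $o(n)$ zeros in each smaller disc. After clearing denominators and dividing by the monic polynomial $T_n$ with these zeros, the convergence becomes locally uniform. For each $\varepsilon>0$, the set $\{|T_n|\le\exp(-\varepsilon n)\}$ is empty or has capacity $\exp(-\varepsilon n/\deg T_n)\to0$. This gives convergence in capacity.

A coordinate vector $v$ does not lie on the principal line, so $\phi(v)=\log|z|+O(1)$ at infinity. Taking Laplacians shows that the normalized zero counting measures converge to the unit measure $(2\pi)^{-1}\Delta\phi(v)$, which is carried by $\Theta$.

Finally, $\mathbb C\setminus\Theta$ has finitely many components, and on each of them $\phi(v)$ is one of the $u_j$. Together with Theorem 1, this leaves only finitely many possible measures. ∎

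### 4.3. Proof of theorem 3.

Let $\vec f$ have the datum $(\rho,v)$. The map $v'\mapsto Yv'$ embeds $\mathbb C^m$ equivariantly in $\mathcal M^m$. Restrict the limit field of Theorem 2 to this subspace.

Each function $\phi(Yv')$ is a continuous selection of the $u_j$, so the restricted field is locally Lipschitz. It satisfies (12), since $Yv$ is a multiple of $\vec f$. By Lemma 7 it is, up to a constant, a realization of some surface. On a dense set it has $m$ distinct values, all taken from the values belonging to $\mathcal R(\vec f)$. So it realizes $\mathcal R(\vec f)$, with principal line $\mathbb Cv$.

Let $M$ be the set of all data. Let $M_{\mathcal R}$ consist of those data for which $\mathcal R$ has a realization with action $\rho$ and principal line $\mathbb Cv$. We have just shown that the sets $M_{\mathcal R}$ cover $M$. They are disjoint by Lemma 4, and nonempty by Lemmas 6 and 4. This proves the first two assertions.

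The set $M$ is constructible over $\mathbb Q$. By Noetherian induction it remains to prove the following: every locally closed $\mathbb Q$-irreducible set $N\subset M$ has a nonempty relatively open subset, defined over $\mathbb Q$, which lies in a single $M_{\mathcal R}$.

A field automorphism of $\mathbb C$ carries a realization to a realization of the same surface. So each $M_{\mathcal R}$ is invariant under such automorphisms. The points of $N$ which are generic over $\mathbb Q$ form one orbit, and hence lie in one set $M_{\mathcal R}$.

Suppose this set contains no open subset of the required kind. Enumerate the proper closed $\mathbb Q$-subvarieties of $N$. Choose a point of $N\setminus M_{\mathcal R}$ outside the first $\nu$ of them, for each $\nu$. By Theorem 1, we may pass to a subsequence lying in one set $M_{\mathcal R'}$ with $\mathcal R'\ne\mathcal R$.

Construction (11) turns this sequence into a point of $M_{\mathcal R'}$. That point satisfies exactly those polynomial equations over $\mathbb Q$ which hold for $\mathcal U$-almost all terms. It is therefore a generic point of $N$, a contradiction. ∎

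## 5. Extremal compact sets in the case $s=1$.

### 5.1. Compact sets and permutations.

For $s=1$ the two branches of $g$ differ in sign. So $Q=w^2$ is rational, with at most simple poles, all in $e$. At a point of $\Gamma$ where $Q$ has order $j\ge-1$, exactly $j+2$ arcs meet. By the maximum principle the complement of $\Gamma$ is connected. Thus $\Gamma$ is a forest whose ends are the poles of $Q$, and $|g|$ is the Green function of its complement. In particular $\Gamma$ determines the surface.

Let $\mathcal K(e)$ consist of these forests and the empty set. For $e'\subset e$, the family $\mathcal K(e')$ consists of those members of $\mathcal K(e)$ whose ends lie in $e'$. We regard $\Gamma\cup e$ as a graph. Its vertices are the points of $e$, possibly isolated, and the points where at least three arcs meet.

Let $\rho$ be a homomorphism from $\pi_1(\overline{\mathbb C}\setminus e,\infty)$ to the permutation group of $\{1,\dots,N\}$. Say that $\Gamma$ *fits* $\rho$ if:

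1. all loops avoiding $\Gamma$ fix the symbol $1$;
2. for each edge, some loop which crosses only that edge moves the symbol $1$.

**Lemma 8.** *Exactly one member of $\mathcal K(e)$ fits $\rho$.*

*Proof.* This is a form of Stahl's characterization of the extremal compact set; see [24] and [23, §4.2.4]. It also follows from our results.

If $\rho$ fixes $1$, only the empty set fits. Otherwise take an algebraic function $f$, holomorphic at infinity, whose distinct branches are permuted as the orbit of $1$. Then $\Gamma$ fits exactly when $f$ is single-valued outside $\Gamma$ and has a nonzero jump across every edge.

The compact set of $\mathcal R(1,f)$ has these properties. Indeed, the line of least norm is locally constant off $\Gamma$, and by Lemma 3(c) it changes across every edge.

Conversely, let $\Gamma$ fit. At each point off $\Gamma$, give the value $-|g|$ to the line of the single-valued branch of $(1,f)$, and the value $|g|$ to all other vectors. This field splits across each edge, so it is a realization with the same principal line. Lemma 4 gives uniqueness. ∎

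### 5.2. Proof of theorem 4.

Choose $\rho$ uniformly at random, and put $\xi=1/N$, $\eta=1-\xi$. For a set $T$ of edges of $\Gamma$ and for $e'\subset e$, let $c_T(e')$ be the number of components which meet $e'$ after the edges in $T$ are deleted.

The loops avoiding the remaining graph generate a subgroup with $c_T(e)-1$ generators, and these generators form part of a free basis. They all fix the symbol $1$ with probability $\xi^{c_T(e)-1}$. By inclusion–exclusion, $\Gamma$ fits with probability $\xi^{-1}Z_e(\Gamma)$, where
$$Z_{e'}(\Gamma)=\sum_T(-1)^{|T|}\xi^{c_T(e')}.$$

To evaluate this sum, color the vertices black or white, with weights $\mu=\xi$ and $\mu=\eta$ respectively. Require the points of $e'$ to be black. The number $\xi^{c_T(e')}$ is the sum, over colorings constant on components, of the product of the weights of the components. In a forest this product equals the product of $\mu$ over the vertices divided by the product of $\mu$ over the retained edges.

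After summation over $T$, an edge with end colors $\sigma,\sigma'$ therefore receives the factor
$$\frac{\delta_{\sigma\sigma'}}{\mu(\sigma)}-1=\frac{\chi(\sigma)\chi(\sigma')}{\xi\eta},\qquad \chi(\text{black})=\eta,\quad\chi(\text{white})=-\xi .$$
The sum over colorings now factors over the vertices. If $E$ is the number of edges, then
$$Z_{e'}(\Gamma)=(\xi\eta)^{-E}\prod_{a\in e'}\xi\eta^{d(a)}\prod_{b\notin e'}\big(\xi\eta^{d(b)}+\eta(-\xi)^{d(b)}\big), \tag{15}$$
where $b$ runs over the vertices outside $e'$.

The product (15) vanishes if $\Gamma$ has an end outside $e'$. It is unchanged by inserting vertices of degree zero or two outside $e'$. Lemma 8, applied to $e'$, therefore gives
$$\sum_{\Gamma\in\mathcal K(e)}Z_{e'}(\Gamma)=\xi\qquad(e'\ne\varnothing).$$
For $e'=\varnothing$ the sum is $1$. (When $|e'|\le1$, only the empty set contributes.)

Multiply these identities by $(-\xi)^{|e\setminus e'|}$ and add them. Put $\Phi_j=\eta^j-(-\xi)^j$. A vertex $b\notin e$ contributes the factor $\xi\eta\,\Phi_{d(b)-1}$. A point $a\in e$ of degree $d$ contributes
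$$\xi\eta^{d}-\xi\big(\xi\eta^{d}+\eta(-\xi)^{d}\big)=\xi\eta\,\Phi_d .$$
The right side becomes $\xi\eta^p+\eta(-\xi)^p=\xi\eta\,\Phi_{p-1}$.

Since $\Phi_0=0$, only compact sets containing $e$ remain. Let $c(\Gamma)$ be the number of components of $\Gamma$, which is the number of vertices minus $E$. We obtain
$$\sum_{\Gamma\supset e}(\xi\eta)^{c(\Gamma)-1}\prod_{a\in e}\Phi_{d(a)}\prod_{b\notin e}\Phi_{d(b)-1}=\Phi_{p-1}. \tag{16}$$

With $A=\eta-\xi$ and $B=\xi\eta$ we have
$$\Phi_0=0,\qquad\Phi_1=1,\qquad\Phi_{j+1}=A\Phi_j+B\Phi_{j-1}.$$
Give $A$ weight one and $B$ weight two. Then $\Phi_j$ is a homogeneous polynomial of weight $j-1$, and each term of (16) has weight
$$2(c(\Gamma)-1)+\sum_{a\in e}(d(a)-1)+\sum_{b\notin e}(d(b)-2)=p-2 .$$
The identity holds for infinitely many values of $B/A^2$, so it holds identically in $A$ and $B$. Setting $A=B=1$ gives $\Phi_j=F_j$ and proves the formula of Theorem 4.

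Every term in that formula is a positive integer. So there are at most $F_{p-1}$ compact sets. Equality holds whenever all of them have $d\le2$ on $e$ and $d\le3$ elsewhere.

Finally, let $e\subset\mathbb R$. Divide its points into consecutive groups of at least two, and take the union of the segments spanned by the groups. The Green function of the complement continues harmonically to the double cover branched at the endpoints, so this union belongs to $\mathcal K(e)$. There are exactly $F_{p-1}$ such divisions, and the bound is attained. ∎
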